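\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\PP}{\mathfrak P}
\newcommand{\br}{\bar\rho}

\begin{document}

\title{On perfect fluid sources of the Kerr metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct stationary axisymmetric solutions of the Einstein-Euler equations on $\mathbb R\times\mathbb R^3$ in which a ball of ideal gas is surrounded by a vacuum that is exactly Kerr. Every mass $M>0$ and every angular momentum occur. There is no singularity, horizon or surface layer, and the surface is a physical vacuum boundary. The star consists of a core with meridional circulation and a differentially rotating envelope, which meet at a contact discontinuity. The same construction provides a fluid source for the far region of every asymptotically flat, stationary, axisymmetric and equatorially symmetric vacuum metric with positive mass and non-zero angular momentum. The proof combines the Cauchy-Kovalevskaya theorem with a gluing theorem for rotating fluids, obtained by a Nash-Moser iteration.
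\end{abstract}

{\it Key Words and Phrases.} Einstein equations, Kerr metric, Rotating stars, Vacuum boundary, Nash-Moser iteration

{\it 2020 Mathematics Subject Classification.} 35N25, 35Q75, 35Q76, 83C05, 83C55, 85A30

\section{Introduction}

T. Makino \cite{Makino16} constructed moving, spherically symmetric gaseous stars with a physical vacuum boundary, and joined them to the Schwarzschild metric. Much is now known about spherical stars; see, e.g., \cite{HadzicLin,HaoXu}. For them the exterior field is dictated by Birkhoff's theorem.

For a rotating star there is no such theorem. Since the discovery of the Kerr metric in 1963 \cite{Kerr} it has been asked whether this metric is the exterior field of any body of perfect fluid; see \cite{Boyer,Hernandez} and the review \cite{Krasinski}. The difficulty is that the matching problem is overdetermined \cite{MarsS}: infinitely many multipole moments must take prescribed values.

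Rotating stars were constructed by Heilig \cite{Heilig} and Makino \cite{Makino18}, but there the exterior field cannot be prescribed. Roos \cite{Roos} attached fluid to a given vacuum metric by the Cauchy-Kovalevskaya theorem, which gives only a thin layer under the surface. The known sources of the Kerr field are disks \cite{BicakL} or have anisotropic stresses \cite{HPH}. Slow rotation calculations give fluid balls which are more oblate than the Kerr field allows \cite{BradleyF}, and have been taken as evidence for a negative answer. To our knowledge the question has remained open.

In this article we answer it in the affirmative, for all $M>0$ and all values of the Kerr parameter $a$. The precise statements are Theorems 1 and 2 in Section 8. There are two ideas.

First, the oblateness caused by rotation is cancelled by a flow in the meridional planes of the core, modelled on Hill's spherical vortex \cite{Hill}. That meridional flows can make a star prolate was observed numerically in \cite{EriguchiMH,BirklSM}. This solves the problem at the leading order in a regime of weak fields and slow motion (Section 4).

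Second, the remaining error is removed by adjusting the distribution of entropy and angular velocity in the envelope. We solve the equations exactly in the core and in two thin layers (Section 5), and glue these pieces (Sections 6 and 7). The model for this step is the gluing of initial data by Corvino and Schoen \cite{Corvino,CorvinoS}. Here, however, one free function has to control both the mass multipoles and the current multipoles, and at the level of principal symbols it does not. We recover the missing estimate from commutators.

We emphasize that the envelope is neither barotropic nor rigidly rotating, and that the density and the tangential velocity jump at the boundary of the core. Nothing is claimed about stability.

\section{Stationary axisymmetric equations}

We put $G=c=1$ and use the signature $(-+++)$. The Einstein-Euler equations are
\begin{equation}
R_{\alpha\beta}=8\pi\Big((\rho+P)U_\alpha U_\beta+\frac12(\rho-P)\mathbf g_{\alpha\beta}\Big),\qquad \nabla_\alpha(nU^\alpha)=0. \label{EE}
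\end{equation}
We always assume

\medskip
(A0)\quad {\bf The fluid is an ideal gas: $P=e^Sn^\gamma$ and $\rho=n+P/(\gamma-1)$, with a fixed $\gamma$ such that $1<\gamma\le2$.}
\medskip

Here $n$ is the rest mass density and $S$ is the entropy. Any pair $(\rho,P)$ with $0<P<(\gamma-1)\rho$ is a state of the gas. We write $h=(\rho+P)/n$.

Let $(\varpi,\phi,z)$ be the cylindrical coordinates of $x=(x^1,x^2,z)$, and put
$$r=|x|,\qquad s=s_1=\varpi^2,\qquad s_2=z^2,\qquad \partial=\tfrac12(\partial_\varpi-i\partial_z).$$
A function is called {\it symmetric} if it is independent of $\phi$ and even in $z$. A smooth or analytic symmetric function is a smooth or analytic function of $(s_1,s_2)$, and $\partial_{s_1},\partial_{s_2}$ map $C^{j+2}$ into $C^j$. We put
\begin{equation}
\Delta_d=\partial_\varpi^2+\frac{d-2}{\varpi}\partial_\varpi+\partial_z^2
=4s\partial_s^2+2(d-1)\partial_s+\partial_z^2,
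\end{equation}
and note that $\partial_z^2=4s_2\partial_{s_2}^2+2\partial_{s_2}$. The symbols $\nabla$, $\dv$ and the inner products of gradients refer to the two-dimensional metric $e^{2\kappa}d\varpi^2+dz^2$. Except in the gluing region we shall have $\kappa=0$.

\subsection*{Rotating flows}

In the envelope we take
\begin{equation}
\mathbf g=-e^{2\nu}dt^2+W^2e^{-2\nu}(d\phi-\omega dt)^2+e^{2\mu}(e^{2\kappa}d\varpi^2+dz^2),\qquad W=\varpi B, \label{metric}
\end{equation}
with $U$ proportional to $\partial_t+\Omega\partial_\phi$. The functions $\nu,B,\omega,\mu,\kappa,\Omega,\rho,P$ are symmetric, $B>0$ and $\nabla W\ne0$. Define $\chi,\V,\Pi,\Sigma$ by
\begin{equation}
\begin{gathered}
e^{\mu+\nu}=e^\chi|\nabla W|,\qquad \V=e^{-2\nu}(\Omega-\omega),\\
\Pi=e^{2\chi-2\nu}P,\qquad \Sigma=e^{2\chi-2\nu}\frac{\rho+P}{1-W^2\V^2},
\end{gathered}\label{defs}
\end{equation}
where $W^2\V^2<1$. The metric is smooth at the axis if and only if $\chi=0$ there. We shall study the system
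\begin{subequations}\label{E}
\begin{align}
&W^{-1}\dv(W\nabla\nu)-\tfrac12W^2e^{-4\nu}|\nabla\omega|^2=4\pi|\nabla W|^2\big((1+W^2\V^2)\Sigma+2\Pi\big),\label{E1}\\
&W^{-1}\dv\nabla W=16\pi|\nabla W|^2\Pi,\label{E2}\\
&W^{-3}e^{4\nu}\dv(W^3e^{-4\nu}\nabla\omega)=-16\pi|\nabla W|^2e^{2\nu}\Sigma\V,\label{E3}\\
&d\Pi+2\Pi(d\nu-\theta)=\Sigma\big(-(1+W^2\V^2)d\nu+\tfrac12\V^2d(W^2)-W^2e^{-2\nu}\V d\omega\big).\label{E4}
\end{align}
\end{subequations}
Here $\theta=A_1d\nu+A_2d(W^2)+A_3d\omega$, with
\begin{gather*}
A_1=\frac{\nabla(W^2)\cdot\nabla\nu}{|\nabla W|^2},\qquad
A_3=-\frac{W^2e^{-4\nu}\nabla(W^2)\cdot\nabla\omega}{4|\nabla W|^2},\\
A_2=-4\pi\Pi-\frac{|\nabla\nu|^2-\frac14W^2e^{-4\nu}|\nabla\omega|^2}{2|\nabla W|^2}.
\end{gather*}
The system does not contain $\chi$. In the variables $(s_1,s_2)$ its coefficients are analytic, also on the axis and on the equator.

\begin{Proposition}\label{P:rot}
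A solution of \eqref{EE} of the above form satisfies \eqref{E} and $d\chi=\theta$. Conversely, let a smooth symmetric solution of \eqref{E} be given between two star-shaped symmetric spheres. Then $\theta=d\chi$ for a symmetric $\chi$ which vanishes on the axis, and \eqref{metric}\eqref{defs} define a solution of \eqref{EE}.
\end{Proposition}

Proof. Everything is invariant under conformal changes of the two-dimensional metric. Using local isothermal coordinates off the axis, we may therefore compute with $\kappa=0$.

The equations \eqref{E1}--\eqref{E3} are the three Einstein equations with indices in $\{t,\phi\}$, in the form given in \cite{BardeenW}. The equation \eqref{E4}, with $d\chi$ in place of $\theta$, is the Euler equation
$$dP=\tfrac12(\rho+P)U^aU^b\,d\mathbf g_{ab},\qquad a,b\in\{t,\phi\}.$$
The other conservation laws hold by symmetry. The trace-free part of the meridional Einstein equations is
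\begin{equation}
\partial^2W-2\partial(\mu+\nu)\partial W+2Q=0,\qquad Q:=W(\partial\nu)^2-\tfrac14W^3e^{-4\nu}(\partial\omega)^2. \label{tf}
\end{equation}
By \eqref{E2} it is equivalent to $\partial\chi=\Theta$, where
$$\Theta:=\theta(\partial)=Q/\partial W-8\pi\Pi W\partial W.$$
This proves the first claim.

For the converse, write $\equiv$ for equality up to a real multiple of $\partial W$. For real functions $a,f$ we have
$$4\bar\partial\big(a(\partial f)^2\big)=2\dv(a\nabla f)\partial f-|\nabla f|^2\partial a.$$
Hence \eqref{E1}, \eqref{E3} and then \eqref{E4} give
\begin{align*}
\bar\partial Q&\equiv8\pi W|\partial W|^2\Big(\big((1+W^2\V^2)\Sigma+2\Pi\big)\partial\nu+\Sigma W^2e^{-2\nu}\V\partial\omega\Big)\\
&\equiv8\pi W|\partial W|^2(2\Pi\Theta-\partial\Pi).
\end{align*}
Since $\partial\bar\partial W=16\pi W\Pi|\partial W|^2$, we get
\begin{align*}
\partial W\,\bar\partial\Theta&\equiv\bar\partial Q-8\pi W\bar\partial\Pi(\partial W)^2-\Theta\,\partial\bar\partial W\\
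&\equiv-8\pi W(\partial\Pi\,\bar\partial W+\bar\partial\Pi\,\partial W)\partial W\equiv0.
\end{align*}
So $\bar\partial\Theta$ is real, that is, $d\theta=0$. The domain is simply connected in the $(s_1,s_2)$-plane. As $A_1,A_3,W^2$ vanish on the axis, $\theta$ has a primitive $\chi$ which vanishes there.

Now the difference of the two sides of the first equation in \eqref{EE} is a multiple $f$ of the meridional part of $\mathbf g$. The Bianchi identity and the Euler equation give $f\,dW=0$. Hence $f=0$. $\square$

\subsection*{Meridional flows}

In the core we take $S$ constant, $\kappa=0$ and
\begin{equation}
\mathbf g=-e^{2\nu}(dt+A)^2+W^2e^{-2\nu}d\phi^2+e^{2\mu}(d\varpi^2+dz^2),\qquad W=\varpi B. \label{metric2}
\end{equation}
Here $A$ is a 1-form in $\varpi,z$ with
$$dA=-Ye^{2\mu-2\nu}W^{-1}d\varpi\wedge dz,$$
and $Y/s$ is a smooth symmetric function. Given a positive function $H(Y)$, we put
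\begin{equation}
U_\alpha dx^\alpha=-\Gamma e^\nu(dt+A)+\beta*dY,\qquad \beta=\frac1{16\pi HWn},
\end{equation}
where $*d\varpi=dz$, $*dz=-d\varpi$. The Lorentz factor $\Gamma$ and the state of the gas are determined by
\begin{equation}
\Gamma^2=1+e^{-2\mu}\beta^2|\nabla Y|^2,\qquad e^\nu h\Gamma=H(Y). \label{Bern}
\end{equation}
With $\zeta=\mu+\nu$ and $\Xi=Y^2e^{-2\nu}W^{-2}$, the equations are
\begin{subequations}\label{C}
\begin{align}
W^{-1}\dv(W\nabla\nu)&=e^{2\mu}\big(4\pi(\rho+3P)+8\pi(\rho+P)(\Gamma^2-1)-\tfrac12\Xi\big),\label{C1}\\
W^{-1}\Delta_2W&=e^{2\mu}\big(16\pi P+8\pi(\rho+P)(\Gamma^2-1)-\tfrac12\Xi\big),\label{C2}\\
\Delta_2\zeta+|\nabla\nu|^2&=e^{2\mu}\big(8\pi P+\tfrac14\Xi\big),\label{C3}\\
\dv\Big(\frac{h\nabla Y}{HWn}\Big)&=16\pi e^{2\mu}H\Big(16\pi H'\Gamma nWe^{-\nu}-\frac{Ye^{-2\nu}}W\Big).\label{C4}
\end{align}
\end{subequations}
We also put
\begin{equation}
\mathcal C=\partial^2W-2\partial\zeta\,\partial W+2W(\partial\nu)^2-8\pi W(\rho+P)\beta^2(\partial Y)^2.
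\end{equation}

\begin{Proposition}\label{P:mer}
Let smooth symmetric functions $\nu,B,\zeta,Y/s$ solve \eqref{Bern}\eqref{C} in a ball about the origin. Suppose that $\mathcal C=0$ on $z=0$, and that $\zeta=\log B$ at the origin. Then \eqref{metric2} is regular on the axis and \eqref{EE} holds.
\end{Proposition}

Proof. The continuity equation is $d(Wn\beta*dY)$ replaced by its divergence form, namely $\dv(Wn\beta*dY)=0$; it holds since $Wn\beta$ is a function of $Y$. For an isentropic fluid the Euler equation says that the contraction of $U$ with $d(hU_\alpha dx^\alpha)$ vanishes. Since $hU_\alpha dx^\alpha=-H(dt+A)+h\beta*dY$, this contraction is
$$\Big(\Gamma e^{-\nu}H'-\beta e^{-2\mu}\dv(h\beta\nabla Y)-\beta HYe^{-2\nu}W^{-1}\Big)dY,$$
which vanishes by \eqref{C4}. So the energy-momentum tensor is divergence free.

For a stationary metric $-N^2(dt+A)^2+\mathbf h$, with $F=dA$, the components of the Ricci tensor in an adapted orthonormal frame are (\cite[\S95]{LandauL})
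\begin{gather*}
R_{00}=N^{-1}D^iD_iN+\tfrac14N^2F_{ij}F^{ij},\qquad R_{0i}=\tfrac12N^{-2}D^j(N^3F_{ji}),\\
R_{ij}=R_{ij}(\mathbf h)-N^{-1}D_iD_jN+\tfrac12N^2F_{ik}F_j{}^k.
\end{gather*}
Here $D$ is the connection of $\mathbf h$. In our case $N^2F_{ij}F^{ij}=2\Xi$ and $R_{0i}=-(*dY)_i/(2We^\nu)$. Thus the $0i$-equations hold by the definition of $\beta$. The equation \eqref{C1} is the $00$-equation, and \eqref{C2} is the difference of the $00$- and $\phi\phi$-equations. The equation \eqref{C3} is the $\phi\phi$-equation for the Einstein tensor.

Hence the residual of \eqref{EE} is a trace-free meridional tensor $E$, and $WE(\partial,\partial)=-\mathcal C$. The Bianchi identity says that $WE$ is divergence free in two dimensions, that is, $\bar\partial\mathcal C=0$. Since $\mathcal C=0$ on $z=0$, it vanishes identically. On the axis $\mathcal C=\frac i2B\,\partial_z(\zeta-\log B)$. So $\zeta=\log B$ along the axis, which is the condition of regularity. $\square$

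\subsection*{The junction}

The bracket $[f]$ denotes the outer value minus the inner value at an interface.

\begin{Proposition}\label{P:junc}
Take a solution given by Proposition \ref{P:mer}. Suppose that $Y/s$ vanishes, with non-zero gradient, on a star-shaped symmetric sphere $\I$. Outside $\I$ take a solution of \eqref{E}, smooth up to $\I$, with $\kappa=0$ near $\I$. Suppose that on $\I$ the two solutions have the same $\nu,B,\nabla\nu,\nabla B$, that $\omega=0$ and $\nabla\omega=0$, and that $\Pi$ equals the inner value of $e^{2\mu}P/|\nabla W|^2$.

Then, for a suitable $A$, the joined metric is of class $C^{1,1}$, the pressure is continuous, $U$ is tangent to $\mathbb R\times\I$ on both sides, and \eqref{EE} holds in the sense of distributions.
\end{Proposition}

Proof. The closed 2-form $dA$ is smooth in $x$ and vanishes on $\I$. Radial integration gives a primitive near $\I$ which vanishes to second order on $\I$. It differs from $A$ by an exact form, so we may assume that $A$ has this property.

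By \eqref{E2} and \eqref{C2}, $[\Delta_2W]=-8\pi W(\rho+P)\beta^2|\nabla Y|^2$, where the right-hand side is evaluated inside. Since $W$ is $C^1$, the jump of its Hessian is a multiple of $dY\otimes dY$. Therefore
$$[\partial^2W]=-8\pi W(\rho+P)\beta^2(\partial Y)^2.$$
Subtracting $\mathcal C=0$ from \eqref{tf}, we get $[\partial\zeta]=0$. Since $\zeta=\log B$ at the poles on both sides, also $[\zeta]=0$. So the metric is $C^1$ and piecewise smooth, and $[P]=0$. Its curvature has no singular part on $\I$, and no fluid crosses $\I$. $\square$

\section{Equilibrium configurations}

We perturb a static star with two layers. Let $\ep>0$ be small, and put $\mathcal E(\eta)=(e^{\ep\eta}-1)/\ep$. In the core we use the isentropic relation
\begin{equation}
h=e^{\ep\eta},\qquad n=\ep\,\mathcal E^{1/(\gamma-1)},\qquad P=\ep^2\frac{\gamma-1}\gamma\,\mathcal E^{\gamma/(\gamma-1)}. \label{eos}
\end{equation}
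In the static envelope we distribute the entropy so that
$$\rho+P=\ep c_*e^{\ep\eta}\mathcal E^2,\qquad P=\tfrac13\ep^2c_*\mathcal E^3,$$
with a constant $c_*>0$. In both layers $dP=\ep(\rho+P)d\eta$. In terms of the area radius $\hat r$, the Tolman-Oppenheimer-Volkoff equations read
$$\frac{d\hat m}{d\hat r}=4\pi\hat r^2\frac\rho\ep,\qquad
\frac{d\eta}{d\hat r}=-\frac{\hat m+4\pi\hat r^3P/\ep}{\hat r(\hat r-2\ep\hat m)}.$$
They are analytic in $\ep$, and at $\ep=0$ they are the Newtonian equations.

We start with $\eta=1$ at the center and stop at $\hat r=r_c$. The small number $r_c$ will be fixed independently of $\ep$. There we restart in the envelope, choosing $c_*$ and the new value of $\eta$ so that $P$ is continuous and $\rho+P$ is halved.

For $\ep=0$ the function $\eta$ has a zero $R<\infty$. Otherwise $\eta\ge\hat m(r_c)/\hat r$, so that $(\hat r\eta)''=-4\pi c_*\hat r\eta^2\le-\mathrm{const}/\hat r$, which is impossible for a positive function. The zero is simple and persists for small $\ep$. Beyond it we attach the Schwarzschild metric.

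We write this solution in isotropic coordinates normalized at infinity. It then has the form \eqref{metric} with $\omega=\kappa=0$ and $B=e^{\mu+\nu}$. We mark its quantities by the subscript $0$. By \eqref{C2}, $\log B_0=O(\ep^2)$. The analytic theory of ordinary differential equations gives the following.

\begin{Proposition}\label{P:static}
The mass $\ep M^\ep$ and the coordinate radii $r_c^\ep,R^\ep$ of the interface and the surface are analytic in $\ep$, and $M^0>0$. In each layer
$$\nu_0/\ep,\qquad \ep^{-2}\log B_0,\qquad \rho_0/\ep,\qquad P_0/\ep^2$$
are analytic in $(\ep,r^2)$ and extend analytically beyond the layer. At the surface $\rho_0$ and $P_0$ vanish exactly to the orders $2$ and $3$.
\end{Proposition}

Let $\Phi,\br,\bar P$ be the values of $\nu_0/\ep,\rho_0/\ep,P_0/\ep^2$ at $\ep=0$, and put $g=\Phi'$. The density $\br$ is strictly decreasing, and $g/r$ is a constant multiple of its mean over the ball of radius $r$. So, in each layer and for $r>0$,
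\begin{equation}
\bar P'=-\br g,\qquad g'+2g/r=4\pi\br,\qquad g>0,\qquad (g/r)'<0. \label{newt}
\end{equation}

\section{Equations for perturbations}

Let $\tau>0$ be a second small parameter. In the envelope we put
\begin{equation}
\begin{gathered}
\nu=\nu_0+\ep\tau\Psi,\qquad \log B=\log B_0+\ep^2\tau b,\qquad \omega=\ep^{3/2}\tau^{1/2}w,\\
\Pi=\Pi_0+\ep^2\tau p,\qquad \kappa=\ep^2\tau k,\qquad \Sigma=\Sigma_0+\ep\tau\sigma,\qquad \V=\ep^{1/2}\tau^{1/2}V.
\end{gathered}\label{scale}
\end{equation}
We divide the four equations \eqref{E} by $\ep\tau$, $\ep^2\tau$, $\ep^{3/2}\tau^{1/2}$, $\ep^2\tau$ respectively. Since the equilibrium is a solution, the resulting equations are analytic in $(\ep,\tau)$ near $(0,0)$. At $\ep=\tau=0$ they are
\begin{subequations}\label{lim}
\begin{gather}
\Delta_3\Psi=4\pi\sigma,\qquad \Delta_4b-2\partial_sk=16\pi p,\qquad \Delta_5w=-16\pi\br V,\label{lim1}\\
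dp+\br\,d\Psi+\sigma\,d\Phi=\tfrac12\br V^2ds.\label{lim2}
\end{gather}
\end{subequations}

In the core we keep \eqref{eos}, and put
\begin{gather*}
\nu=\ep\hat\nu,\qquad\log B=\ep^2\hat b,\qquad\zeta=\ep^2\hat\zeta,\qquad Y=16\pi\ep^{3/2}\tau^{1/2}sy,\\
\log H=\ep\big(c^\ep+\tau c_1+10\tau sy\big).
\end{gather*}
Here $c^\ep$ is the constant value of $\eta+\nu_0/\ep$ in the static core, and $c_1$ will be chosen below. Since
$$|\nabla(sy)|^2/s=4(y+sy_s)^2+sy_z^2,$$
the equations \eqref{Bern} determine $\eta$, for small $\ep,\tau$, as an analytic function of $\ep,\tau,s$, the unknowns, and $y_s,y_z$. We divide \eqref{C} by $\ep,\ep^2,\ep^2,16\pi\ep^{1/2}\tau^{1/2}\varpi$. The result is analytic in $(\ep,\tau,s,z)$. At $\ep=0$ it is
\begin{equation}
\begin{gathered}
\Delta_3\hat\nu=4\pi\hat\rho,\qquad \Delta_4\hat b=16\pi\hat P+8\pi\tau\frac{|\nabla(sy)|^2}{s\hat\rho},\qquad \Delta_2\hat\zeta+|\nabla\hat\nu|^2=8\pi\hat P,\\
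\frac1\varpi\dv\frac{\nabla(sy)}{\varpi\hat\rho}=10\hat\rho,\qquad
\eta+\hat\nu+\tau\frac{|\nabla(sy)|^2}{2s\hat\rho^2}=c^0+\tau c_1+10\tau sy,
\end{gathered}\label{core0}
\end{equation}
where $\hat\rho=\eta^{1/(\gamma-1)}$ and $\hat P=(\gamma-1)\hat\rho^\gamma/\gamma$.

At $\tau=0$ the equation for $y$ on the static core is linear and has radial solutions. For $\ep=0$ it reads
\begin{equation}
\Delta_5y-\frac{\br'}{\br}\Big(\partial_ry+\frac{2y}r\Big)=10\br^2. \label{hill}
\end{equation}
Its regular radial solutions are $r^2+O(r^4)+C(1+O(r^2))$. For small $r_c$ and $\ep$, let $y^\ep$ be the regular radial solution which vanishes at $r_c^\ep$. Then
$$y^0=r^2-r_c^2+O(r_c^4),\qquad (y^0)'/r=2+O(r_c^2)\qquad(r\le r_c).$$

Let $\Psi,b,p,\sigma$ denote, in the core, the coefficients of $\tau$ in $\hat\nu,\hat b,\hat P,\hat\rho$. By \eqref{core0},
\begin{equation}
\begin{gathered}
p=\br\big(l_0+\tfrac12sl-\Psi\big),\qquad \sigma=-\frac{\br'p}{\br g},\\
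\Delta_3\Psi=4\pi\sigma,\qquad \Delta_4b=16\pi p+8\pi\frac{|\nabla(sy^0)|^2}{s\br},
\end{gathered}\label{core1}
\end{equation}
where $l_0=c_1-2(y^0)^2/\br^2$ and
\begin{equation}
l=20y^0-\frac{4y^0(y^0)'/r+((y^0)')^2}{\br^2}=8r^2-12r_c^2+O(r_c^4)<0\qquad(r\le r_c). \label{neg}
\end{equation}
In the envelope the place of $l$ will be taken by the square of the angular velocity. The opposite sign in \eqref{neg} is the reason for introducing the core.

Let the interface be $r=r_c+\tau\xi$ to first order. The continuity of the pressure and of $\nu,B,\nabla\nu,\nabla B$ then becomes
\begin{equation}
[p]=g[\br]\xi,\qquad[\Psi]=0,\qquad[\partial_r\Psi]=-4\pi[\br]\xi,\qquad[b]=[\partial_rb]=0. \label{jump}
\end{equation}

We call a function of the form $a_0(r)+sa_1(r)$ {\it quadrupolar}. The operators $\Delta_d$ preserve this class and act on it as ordinary differential operators.

\begin{Proposition}\label{P:model}
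There are a constant $c_1$, a smooth function $\Omega_*>0$ on $[r_c,R]$, and quadrupolar functions $\Psi_*,b_*,p_*,\sigma_*,w_*$ and $\xi$ with the following properties.

(i) The equations \eqref{core1} hold in the core and \eqref{jump} hold at $r_c$. The equations \eqref{lim} hold in the envelope with $k=0$ and $V=\Omega_*$. The function $w_*$ is radial, and $w_*=w_*'=0$ at $r_c$.

(ii) $\Psi_*,w_*,b_*$ have $C^1$ extensions to $r>R$ given by
$$\Psi_*=-M_1/r,\qquad w_*=w_\infty+2J_1/r^3,\qquad\Delta_4b_*=0,$$
with constants $M_1,w_\infty$ and $J_1>0$.

(iii) $\Omega_*$ equals a constant $\Omega_0$ near $r_c$ and near $R$, but is not constant. Near $r_c$ and $R$ all the functions extend analytically from each side.
\end{Proposition}

Proof. Take $\Omega_*=\Omega_0(1+\varphi)$ with $0\le\varphi\in C_0^\infty(r_c,R)$, $\varphi\ne0$. In the envelope put $l=\Omega_*^2$ and $l_0=c_1$. In both layers put
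$$q=\br(l_0+\tfrac12sl),\qquad p=q-\br\Psi.$$
Then \eqref{lim2} is equivalent to
$$\sigma=(\br'\Psi-\partial_rq|_s)/g.$$
We define $\xi$ by the first condition of \eqref{jump}.

Write $\Psi=\psi(r)+g(r)e(r)P_2(z/r)$, where $P_2$ is the Legendre polynomial, and note that $s=\frac23r^2(1-P_2)$. By \eqref{newt}, $g''+2g'/r-2g/r^2=4\pi\br'$. So the $P_2$-component of $\Delta_3\Psi=4\pi\sigma$ is
$$(r^2g^2e')'-4g^2e=\frac{4\pi}3r^4\times\begin{cases}\br'l&(r<r_c),\\(\br l)'&(r>r_c),\end{cases}$$
and \eqref{jump} gives $[e]=0$ and $[r^2g^2e']=\frac{4\pi}3r_c^4[\br l]$.

Let $f\sim r$ be the $C^1$ solution of $(r^2g^2f')'=4g^2f$ which is regular at the center. The equation shows that $f>0$ and $f'>0$ for $r>0$. If $e$ is regular at the center, Green's formula and an integration by parts in the envelope give
\begin{equation}
\frac3{4\pi}r^2g^2(e'f-ef')\Big|_{r=R}
=\int_0^{r_c}r^4f\br'l\,dr-r^4f\br l\Big|_{r_c-0}-\int_{r_c}^R\br\,\Omega_*^2(r^4f)'dr. \label{balance}
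\end{equation}
By \eqref{neg} the first two terms on the right give a positive number, independent of $\Omega_0$. The last integral is a positive multiple of $\Omega_0^2$. We choose $\Omega_0>0$ so that \eqref{balance} vanishes. After subtracting a multiple of $f$ from $e$, we have $e(R)=e'(R)=0$.

For $\psi$ take any solution of the radial component which is regular at the center. Its harmonic $C^1$ extension to $r>R$ is $\mathrm{const}-M_1/r$. Adding one and the same constant to $\psi$ and $c_1$ changes neither $p$ nor $\sigma$, and so we can remove this constant.

Finally $b_*$ and $w_*$ are obtained by integrating outwards. From $(r^4w_*')'=-16\pi r^4\br\Omega_*$ we get $J_1=\frac{8\pi}3\int_{r_c}^Rr^4\br\Omega_*dr>0$. The analyticity follows from the differential equations. $\square$

\medskip
We put $\vec u=(\Psi,b,w,p,k)$ and $\vec u_*=(\Psi_*,b_*,w_*,p_*,0)$. The forms $d\Phi$ and $ds$ are linearly independent in the $(s_1,s_2)$-plane, since $\partial_{s_2}\Phi=g/(2r)$. Moreover $\Omega_*>0$. Therefore, on a compact shell where $\br>0$, for small $\ep,\tau$ and for $\vec u$ near $\vec u_*$, the scaled equation \eqref{E4} can be solved for $(\sigma,V)$ near $(\sigma_*,\Omega_*)$. The solution is an analytic function of $\ep,\tau,s_1,s_2,\vec u,\partial_{s_1}\vec u,\partial_{s_2}\vec u$. Inserting it into the scaled equations \eqref{E1}--\eqref{E3}, we obtain three equations for five unknowns, which we write as
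\begin{equation}
\PP(\vec u)=0. \label{main}
\end{equation}

\section{Cauchy problems}

We fix a vacuum metric which satisfies

\medskip
(A1)\quad {\bf It has the form \eqref{metric} for large $r$, with $B=1$, $\kappa=0$, symmetric coefficients and a regular axis, and
$$\nu=-M/r+O(r^{-3}),\qquad\omega=2J/r^3+O(r^{-4})$$
with $M>0$, $J>0$. The remainders may be differentiated once.}
\medskip

Thus $(\varpi,z)$ are its Weyl coordinates. The Kerr metric with $a>0$ satisfies (A1) with $J=Ma$. Indeed, in Boyer-Lindquist coordinates $(\hat r,\vartheta)$ put $D=\hat r^2-2M\hat r+a^2$ and $\mathcal A=(\hat r^2+a^2)^2-a^2D\sin^2\vartheta$. Then
\begin{gather*}
\varpi=\sqrt D\sin\vartheta,\qquad z=(\hat r-M)\cos\vartheta,\\
e^{2\nu}=1-\frac{2M\hat r(\hat r^2+a^2)}{\mathcal A},\qquad\omega=\frac{2Ma\hat r}{\mathcal A},
\end{gather*}
and $\hat r=r+M+O(1/r)$.

For $\lambda>0$ the functions $\nu^\lambda(x)=\nu(x/\lambda)$ and $\omega^\lambda(x)=\lambda^{-1}\omega(x/\lambda)$ describe the same metric multiplied by $\lambda^2$. From now on we determine $\lambda$ and $\tau$ from $\ep$ by
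\begin{equation}
\lambda M=\ep(M^\ep+\tau M_1),\qquad\lambda^2J=\ep^{3/2}\tau^{1/2}J_1. \label{param}
\end{equation}
Eliminating $\lambda$, we get $\tau=\ep J^2(M^\ep+\tau M_1)^4/(M^4J_1^2)$. So there is a solution for small $\ep$, and $\tau/\ep$ and $\lambda/\ep$ have positive limits as $\ep\to0$.

We use the Cauchy-Kovalevskaya theorem in its quantitative form (see \cite{John}). The size of the complex neighborhood on which the solution exists, and a bound for it there, depend only on radii of holomorphy and bounds for the equations and the data. The solution is analytic in any parameter in which they are analytic. By Montel's theorem and uniqueness, it converges with all its derivatives if they converge uniformly on fixed complex neighborhoods.

\begin{Proposition}\label{P:in}
Let $r_c$ be sufficiently small. For small $\ep$ there are a core, an analytic interface $\I$, and an analytic solution $\vec u_-$ of \eqref{main} on a fixed neighborhood of $r=r_c$, which satisfy the hypotheses of Proposition \ref{P:junc}. As $\ep\to0$, $\I$ tends to the sphere $r=r_c$, and $\vec u_-\to\vec u_*$ with all derivatives.
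\end{Proposition}

Proof. In this proof $\ep$ and $\tau$ can be regarded as independent.

The coefficient $y_1$ of $\tau$ in $y$ has to solve the linearization of the fourth equation of \eqref{core0}. Its left-hand side is that of \eqref{hill}, and its right-hand side is quadrupolar, because $\sigma_*$ is. The homogeneous equation has regular solutions $1+O(r^2)$ and $(5s-4r^2)(1+O(r^2))$. So, for small $r_c$, there is a regular quadrupolar solution with
\begin{equation}
y_1=-(y^0)'\xi\qquad\text{on }r=r_c. \label{y1}
\end{equation}

We solve the scaled system \eqref{C} in the variables $(s,z)$, starting from $z=0$. The $z$-derivatives vanish there, and
$$\hat\nu=\nu_0/\ep+\tau\Psi_*,\qquad\hat b=\ep^{-2}\log B_0+\tau b_*,\qquad y=y^\ep+\tau y_1.$$
The datum for $\hat\zeta$ is determined by $\hat\zeta=\hat b$ at the origin and by $\mathcal C=0$, which on $z=0$ reads
$$2\zeta_\varpi W_\varpi=2W_{\varpi\varpi}-\Delta_2W+2W\nu_\varpi^2-8\pi W(\rho+P)\beta^2Y_\varpi^2.$$
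We insert \eqref{C2} and divide by $\ep^2\varpi$. The result is a regular analytic differential equation for $\hat\zeta$ as a function of $s$, which is a quadrature when $\ep=0$.

The solution exists on a ball whose radius does not depend on $r_c$. To see this, subtract from $\hat\nu,\hat b,\hat\zeta$ their static central values. At $\ep=\tau=0$ the equations and the data then depend on $r_c$ only through the small constant $C$ in $y^0$. The functions $\Psi_*,b_*,y_1$ of the core solve linear ordinary differential equations whose coefficients are holomorphic in a punctured disc independent of $r_c$. Being regular at the center, they are holomorphic in this disc. So the radii of holomorphy and the bounds are independent of $r_c$, provided that $\ep,\tau$ are small depending on $r_c$. We now fix $r_c$ smaller than the radius of existence. By uniqueness the solution is even in $z$, and Proposition \ref{P:mer} applies.

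By uniqueness again, at $\tau=0$ the solution consists of the static core and $y^\ep$. Likewise the $\tau$-derivative of $(\hat\nu,\hat b,y)$ at $\ep=\tau=0$ is $(\Psi_*,b_*,y_1)$. By \eqref{y1}, the function $y$ vanishes on an analytic sphere
$$\I:\quad r=r_c^\ep+\tau\big(\xi+O(|\ep|+|\tau|)\big).$$

On $\I$ we prescribe the Cauchy data of $\Psi,b,w$ and the value of $p$ required by Proposition \ref{P:junc}. In \eqref{scale} the static envelope is understood to be continued analytically across $r_c^\ep$. The equilibrium satisfies the junction conditions, so these data are analytic in $(\ep,\tau)$, in spite of the division by $\tau$. We have $[\Phi'']=4\pi[\br]$ and $[\bar P']=-g[\br]$, while $B_0$ is $C^2$. Hence, by \eqref{jump}, the data at $\ep=\tau=0$ are those of $\vec u_*$ on the outer side.

We put $k=0$, and we let $p-p_*$ be constant along rays. Then \eqref{main} is a semilinear analytic system for $\Psi,b,w$ with the principal part $4(s_1\partial_{s_1}^2+s_2\partial_{s_2}^2)$. The compact segment $s_1+s_2=r_c^2$, $s_1,s_2\ge0$, is non-characteristic, also at its end points. The Cauchy-Kovalevskaya theorem gives $\vec u_-$ and its convergence. $\square$

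\begin{Proposition}\label{P:out}
For small $\ep$ there is an analytic solution of \eqref{E} with $\kappa=0$ on a fixed neighborhood of $r=R$, with the following properties. Its scaled variables $\vec u_+,\sigma,V$ tend to $\vec u_*,\sigma_*,\Omega_0$ with all derivatives. There is an analytic sphere $\mathcal S$, tending to $r=R$, inside which $\Sigma,\Pi$ are positive, and on which they vanish exactly to the orders $2$ and $3$. Along $\mathcal S$ the metric joins the vacuum metric $(\nu^\lambda,\omega^\lambda)$ with regularity $C^3$.
\end{Proposition}

Proof. We first claim that, on a fixed complex neighborhood of $r=R$,
\begin{equation}
\nu^\lambda=-\lambda M/r+O(\lambda^3),\qquad\omega^\lambda=2\lambda^2J/r^3+O(\lambda^3). \label{holo}
\end{equation}
In terms of the vector field $X=\omega\partial_\phi$ on $\mathbb R^3$ and $X_{ij}=\partial_iX_j+\partial_jX_i$, the vacuum equations \eqref{E1}\eqref{E3} are
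$$\Delta\nu=\tfrac14e^{-4\nu}X_{ij}X_{ij},\qquad\Delta X_j=4X_{ij}\partial_i\nu.$$
The remainders in \eqref{holo}, divided by $\lambda^3$, are bounded in $C^1$ on a real shell by (A1). They solve semilinear analytic elliptic systems with uniformly bounded coefficients. The interior analytic estimates \cite{Morrey} give the claim. The same expansion holds for the Schwarzschild metric of mass $\ep M^\ep$.

Outside the equilibrium $B_0$ equals $B_S=1-(\ep M^\ep)^2/(4r^2)$. With the exterior branch of $b_*$ put
$$W=\varpi(B_S+\ep^2\tau b_*).$$
Then $\Delta_2W=0$. Let $\tilde W$ be the conjugate harmonic function which is odd in $z$. We use $(W,\tilde W)$ as the Weyl coordinates of the metric $(\nu^\lambda,\omega^\lambda)$. We also add the constant $\ep^{3/2}\tau^{1/2}w_\infty$ to $\omega^\lambda$, by a uniform rotation of $\phi$. This writes the vacuum metric near $r=R$ in the form \eqref{metric} with $\kappa=0$.

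The pair $(W,\tilde W)$ differs by $O(\ep^2\tau)$ from the Weyl coordinates of the static exterior, whose potential we denote by $\nu_S$. So \eqref{param} and \eqref{holo} give, on a fixed complex neighborhood,
\begin{equation}
\begin{gathered}
\nu=\nu_S+\ep\tau(\Psi_*+O(\ep)),\qquad\log B=\log B_S+\ep^2\tau(b_*+O(\ep)),\\
\omega=\ep^{3/2}\tau^{1/2}(w_*+O(\ep)).
\end{gathered}\label{ext}
\end{equation}

On the inner side of $R$ the function $\xi_+=-p_*/(\br g)=(\Psi_*-c_1-\frac12\Omega_0^2s)/g$ is analytic, and $\sigma_*=\xi_+\br'$. We put $\mathcal T(x)=(1+\tau\xi_+/r)x$ and
$$\mathcal S=\{|\mathcal T(x)|=R^\ep\},\qquad\Pi=\Pi_0\circ\mathcal T,\qquad\Sigma=(1+\tau\varsigma)\,\Sigma_0\circ\mathcal T.$$
Then $p$ and $\sigma$ are analytic in $(\ep,\tau)$. At $(0,0)$ they equal $p_*$ and $\sigma_*+\br\varsigma$.

By Proposition \ref{P:static}, the quotients $\Pi_0/\Sigma_0$ and $d\Pi_0/\Sigma_0$ are analytic across $R^\ep$. So \eqref{E4} remains analytic after division by $\ep\tau\,\Sigma_0\circ\mathcal T$. At $\ep=\tau=0$ it becomes
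$$\varsigma\,d\Phi=\tfrac12(V^2-\Omega_0^2)ds.$$
Hence it determines $(\varsigma,V)$ near $(0,\Omega_0)$ as analytic functions of $\ep,\tau,s_1,s_2$, of $\Psi,b,w$ and of their first derivatives in $(s_1,s_2)$.

We solve \eqref{E1}--\eqref{E3} for $\Psi,b,w$, with the Cauchy data of the vacuum metric on $\mathcal S$. The static envelope and the Schwarzschild metric agree to third order at $R^\ep$, and $\mathcal S$ is at distance $O(\tau)$ from this sphere. So \eqref{ext} and Proposition \ref{P:model}(ii) show that the data tend to those of $\vec u_*$. This gives $\vec u_+$ and its convergence.

Let $d$ be the distance to $\mathcal S$. The matter terms are $O(d^2)$ in \eqref{E1}\eqref{E3} and $O(d^3)$ in \eqref{E2}. So the fluid and vacuum solutions differ by $O(d^4)$ in $\nu,\omega$, and by $O(d^5)$ in $B$. They then differ by $O(d^3)$ in $\theta$. Since $\chi=0$ on the axis for both, they differ by $O(d^4)$ in $\chi$ and $\mu$. $\square$

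\medskip
Choose disjointly supported radial cut-off functions $\chi_-,\chi_+$ in the neighborhoods of Propositions \ref{P:in} and \ref{P:out}, and radii $r_c<r_1<r_2<R$. We arrange that $\chi_-=1$ near $[r_c,r_1]$, that $\chi_+=1$ near $[r_2,R]$, and that $\Omega_*-\Omega_0$ is supported in $(r_1,r_2)$. Put
\begin{equation}
\vec u_0=\vec u_*+\chi_-(\vec u_--\vec u_*)+\chi_+(\vec u_+-\vec u_*),\qquad
\mathfrak A_\varrho=\{r_1-\varrho<r<r_2+\varrho\}.
\end{equation}
Then $\PP(\vec u_0)$ is supported in $\mathfrak A_0$. As $\ep\to0$, we have $\vec u_0\to\vec u_*$ and $\PP(\vec u_0)\to0$ with all derivatives.

\section{Analysis of the linearized equation}

We work on $\mathfrak A_{\varrho_*}$ with a small fixed $\varrho_*>0$. The norms $|\cdot|_j$ and $\|\cdot\|_j$ are those of $C^j$ and $H^j$ in the Cartesian coordinates. The index $a$ runs over $1,2$.

Let a smooth symmetric $\vec u$ near $\vec u_*$ be given. With $(G^1,G^2,G^3)=(\nu,W^2,\omega)$, the equation \eqref{E4} has the form $d\Pi=\Lambda_idG^i$, where
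\begin{gather*}
\Lambda_1=-(1+W^2\V^2)\Sigma+2\Pi(A_1-1),\qquad\Lambda_2=\tfrac12\Sigma\V^2+2\Pi A_2,\\
\Lambda_3=-\Sigma W^2e^{-2\nu}\V+2\Pi A_3.
\end{gather*}
For symmetric $v_1,v_2,v_3,q_1,q_2$ we consider the variation $\vec h=\delta\vec u$ given by
\begin{equation}
\begin{gathered}
(\delta\Psi,\delta b,\delta w)=(v_1,v_2,v_3),\qquad\delta k=v_2+sq_2,\\
\delta p=q+\frac{\Lambda_i\delta G^i}{\ep^2\tau},\qquad q=sz^2q_1.
\end{gathered}\label{good}
\end{equation}
By \eqref{scale} the coefficients in $\delta p$ are analytic in $(\ep,\tau)$, and $\delta p=q-\br v_1$ at $(0,0)$.

We identify a symmetric triple $(v_1,v_2,v_3)$ with the $\mathbb R^4$-valued function $v=(v_1,v_2,x^1v_3,x^2v_3)$, and do the same for the values of $\PP$. The functions so obtained are exactly the smooth $\mathbb R^4$-valued functions which are equivariant under $O(2)$ and even in $z$. We call all such equivariant functions symmetric, too. We put $\vec q=(q_1,q_2)$ and
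$$\mathcal D=e^{-2\kappa}(\partial_{x^1}^2+\partial_{x^2}^2)+\partial_z^2.$$

\begin{Proposition}\label{P:struct}
We have $D\PP(\vec u)\vec h=\mathcal Lv+\mathcal B\vec q$, where $\mathcal L-\mathcal D$ and $\mathcal B$ are equivariant differential operators of first order in the Cartesian coordinates. Their coefficients are smooth functions of $\ep,\tau,x$ and the $(s_1,s_2)$-derivatives of $\vec u$ up to order two. For $\ep=\tau=0$ and $\vec u=\vec u_*$ they are
\begin{align*}
\mathcal L_0v&=\Big(\Delta v_1-4\pi\frac{\br'}gv_1,\ \ \Delta v_2+16\pi\br v_1,\ \ \Delta(x^av_3)\Big),\\
\mathcal B_0\vec q&=\Big(\frac{4\pi r}{gz}\partial_zq,\ \ -16\pi q-\partial_a(x^aq_2),\ \ \frac{8\pi}{\Omega_*}\Big(\partial_aq-\frac{x^a}z\partial_zq\Big)\Big).
\end{align*}
\end{Proposition}

Proof. Call a linear expression {\it regular} in $f$ if it is a combination of $f$, $\varpi\partial_\varpi f$, $z\partial_zf$ with smooth symmetric coefficients. If $f'$ is symmetric, then $\nabla f'\cdot\nabla f$ is regular in $f$. The expressions $q,\partial_{s_1}q,\partial_{s_2}q$ are regular in $q_1$.

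By \eqref{good}, the linearization of $d\Pi=\Lambda_idG^i$ is
\begin{equation}
\ep^2\tau\,dq=\delta\Lambda_i\,dG^i-\delta G^i\,d\Lambda_i. \label{linE}
\end{equation}
Derivatives enter $\Lambda_i$ only through inner products of gradients. So the two components of \eqref{linE} give $\delta\sigma$ and $\delta V$ as regular expressions in $v_1,v_2,v_3,q_1,q_2$. In the $ds_2$-component, $\delta V$ and $v_3$ always carry a factor $s$. Therefore $v_3$ enters $\delta\sigma$ only with a factor $s$. The same is true for $\delta p$, since $\Lambda_3$ has this factor.

Up to terms whose variations are regular, the left-hand sides of \eqref{E1}--\eqref{E3} are
$$\mathcal D\nu,\qquad\mathcal D\log B+2e^{-2\kappa}\partial_s(\log B-\kappa),\qquad(\mathcal D+4e^{-2\kappa}\partial_s)\omega.$$
Here $\partial_s(\delta b-\delta k)=-\partial_s(sq_2)$ is regular, and
$$x^a(\mathcal D+4e^{-2\kappa}\partial_s)v_3=\mathcal D(x^av_3).$$
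In the first two equations $v_3$ and $\delta V$ occur only with a factor $s$, and $sv_3=x^a(x^av_3)$. This proves the first claim.

At $\ep=\tau=0$, $\vec u=\vec u_*$, the equation \eqref{lim2} gives $\delta\sigma=(\br'v_1-\partial_rq|_s)/g$ and $\br\Omega_*\delta V=\partial_sq|_r$. The formulas follow from \eqref{lim1}, since $\partial_r|_s=(r/z)\partial_z$ and $2x^a\partial_s|_r=\partial_a-(x^a/z)\partial_z$ on symmetric functions. $\square$

\medskip
We take adjoints with respect to the Lebesgue measure. For $Z=(\alpha_1,\alpha_2,X_1,X_2)$ we have
\begin{align}
\mathcal L_0^*Z&=\Big(\Delta\alpha_1-4\pi\frac{\br'}g\alpha_1+16\pi\br\alpha_2,\ \ \Delta\alpha_2,\ \ \Delta X_a\Big),\label{L*}\\
\mathcal B_0^*Z&=(-4\pi sz^2\,\mathcal N,\ \ x^a\partial_a\alpha_2),\nonumber\\
\mathcal N&:=\partial_z\frac{r\alpha_1}{gz}+4\alpha_2+\frac2{\Omega_*}\Big(\partial_aX_a-\partial_z\frac{x^aX_a}z\Big).\label{N}
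\end{align}
Here we used that $\partial_a-(x^a/z)\partial_z$ annihilates radial functions.

\begin{Proposition}\label{P:inj}
If $Z$ is symmetric, and $\mathcal L_0^*Z=0$ and $\mathcal B_0^*Z=0$ in $\mathfrak A_0$, then $Z=0$.
\end{Proposition}

Proof. The operator $\mathcal L_0^*$ is elliptic with analytic coefficients, so $Z$ is analytic. Thus in the equation $\mathcal N=0$, for $z>0$, everything except $\Omega_*$ is analytic. The same equation with $\Omega_0$ in place of $\Omega_*$ holds near $r_1$, and hence everywhere. Subtracting, we see that the last bracket in \eqref{N} vanishes where $\Omega_*\ne\Omega_0$, and hence everywhere.

Write $X_a=x^a\psi$, and let $\vartheta$ be the polar angle. The bracket equals
$$\frac1{\sin\vartheta}\partial_\vartheta(\psi\sin\vartheta\tan\vartheta).$$
Since $\psi$ is bounded at the axis, $\psi=0$.

The function $\alpha_2$ is harmonic, even in $z$, and satisfies $\partial_\varpi\alpha_2=0$. So it is constant. We integrate $\partial_z(r\alpha_1/gz)=-4\alpha_2$ and use that $\alpha_1$ is even. This gives $\alpha_1=-4\alpha_2z\Phi_z$ near the equator, and hence everywhere. Since $(\Delta-4\pi\br'/g)\Phi_z=0$, the first component of \eqref{L*} becomes
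$$\alpha_2(\Phi_{zz}-2\pi\br)=0.$$
By \eqref{newt}, $\Phi_{zz}=g/r+z^2(g/r)'/r$ is not radial. Hence $\alpha_2=\alpha_1=0$. $\square$

\medskip
The following estimate is the main point of the gluing.

\begin{Proposition}\label{P:obs}
Let $\varrho_*,\ep,\tau$ be small, and let $\vec u-\vec u_*$ be small in a sufficiently high, fixed $C^j$ norm. Then, for $0\le\varrho\le\varrho_*$, every symmetric solution $Z\in C^\infty(\overline{\mathfrak A}_\varrho)$ of $\mathcal L^*Z=0$ satisfies
\begin{equation}
\|Z\|_{H^5(\mathfrak A_\varrho)}\le C\|\mathcal B^*Z\|_{H^7(\mathfrak A_\varrho)}, \label{obs}
\end{equation}
with $C$ independent of $\varrho,\ep,\tau,\vec u$.
\end{Proposition}

Proof. Let $\mathcal O_0Z$ be the list consisting of $\mathcal B^*Z$, the Lie derivative of $Z$ along $\partial_\phi$, and $\partial_{x^1}X_2-\partial_{x^2}X_1$. The last two entries vanish for symmetric $Z$. Define
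$$\mathcal O_{j+1}=\mathcal D\mathcal O_j-\mathcal O_j\mathcal L^*,\qquad j=0,1,2.$$
Since $\mathcal L^*$ and $\mathcal D$ have the same scalar principal symbol, $\mathcal O_j$ has order $j+1$. If $\mathcal L^*Z=0$, then $\mathcal O_jZ=\mathcal D^j\mathcal O_0Z$. So it suffices to prove, for all symmetric $Z\in H^5(\mathfrak A_\varrho)$,
\begin{equation}
\|Z\|_5\le C\Big(\|\mathcal L^*Z\|_3+\sum_{j=0}^3\|\mathcal O_jZ\|_{4-j}\Big). \label{noloss}
\end{equation}
All the operators on the right are bounded on $H^5$. Hence \eqref{noloss} is stable under small changes of the coefficients and, after a radial change of variables, of the domain. We may therefore assume that $\varrho=0$, $\mathcal L=\mathcal L_0$ and $\mathcal B=\mathcal B_0$.

We regard the $\mathcal O_j$ as boundary operators for $\mathcal L_0^*$, and check the Lopatinskii condition. Let $x_0\in\partial\mathfrak A_0$, let $\mathbf n$ be the outer unit normal and $\mathbf t$ a unit tangent vector at $x_0$, and put $\mathbf k=\mathbf n+i\mathbf t$. The decaying solutions of the frozen problem are $e^{\mathbf k\cdot x}\hat Z$ with $\hat Z\in\mathbb C^4$. Let $o_j(x,\mathbf k)$ be the principal symbol of $\mathcal O_j$, with $\partial_x$ replaced by $\mathbf k$. We claim that
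\begin{equation}
o_j(x_0,\mathbf k)\hat Z=0\quad(0\le j\le3)\qquad\text{implies}\qquad\hat Z=0. \label{lop}
\end{equation}
As $\mathcal L_0^*-\Delta$ has order zero, $o_{j+1}=2\mathbf k\cdot\partial_xo_j$. The coefficients are analytic near $x_0$. So the hypothesis of \eqref{lop} says that $o_0(x,\mathbf k)\hat Z$ vanishes to order at least four at $\upsilon=0$ on the complex line $x=x_0+\upsilon\mathbf k$.

If $x_0^1\mathbf t_2-x_0^2\mathbf t_1\ne0$, the symbol of the Lie derivative gives $\hat Z=0$. Otherwise we may assume, after a rotation, that $x_0$ and $\mathbf k$ lie in the plane $x^2=0$. Then $\mathbf k_3=\pm i\mathbf k_1\ne0$. The symbol of the curl gives $\hat X_2=0$. The symbol $x^1\mathbf k_1\hat\alpha_2$ of the second component of $\mathcal B_0^*$ gives $\hat\alpha_2=0$. Up to a constant factor, the symbol of the first component is
$$(x^1)^2z\Big(\frac r{g(r)}\mathbf k_3\hat\alpha_1+\frac2{\Omega_0}(z\mathbf k_1-x^1\mathbf k_3)\hat X_1\Big).$$
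Since $x_0\ne0$, the factor $(x^1)^2z$ vanishes to order at most two. So the bracket and its derivative vanish at $\upsilon=0$. Along the line, $z\mathbf k_1-x^1\mathbf k_3$ is a non-zero constant. On the other hand $dr/d\upsilon=\pm1$ at $\upsilon=0$, and $(r/g)'\ne0$ by \eqref{newt}. Hence $\hat\alpha_1=0$, and then $\hat X_1=0$. This proves \eqref{lop}.

By compactness the injectivity in \eqref{lop} is uniform in $x_0$ and $\mathbf t$. The tangential Fourier transform then bounds the boundary values of a solution of the frozen half-space problem by those of the frozen $\mathcal O_jZ$. Localizing as usual (\cite{ADN}; see \cite{Solonnikov} for redundant boundary conditions), we obtain
$$\|Z\|_5\le C\Big(\|\mathcal L_0^*Z\|_3+\sum_{j=0}^3\|\mathcal O_jZ\|_{H^{7/2-j}(\partial\mathfrak A_0)}+\|Z\|_0\Big).$$
By the trace theorem this is \eqref{noloss} with the additional term $\|Z\|_0$. For symmetric $Z$ this term is removed by Rellich's theorem and Proposition \ref{P:inj}. $\square$

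\begin{Proposition}\label{P:solve}
There are an integer $m$ and a number $\delta_0>0$ with the following property. Let $\ep,\tau,|\vec u-\vec u_*|_m\le\delta_0$, and let $0\le\varrho<\varrho+d\le\varrho_*/2$. Let $F$ be smooth, symmetric and supported in $\overline{\mathfrak A}_\varrho$. Then, for each $K$, there is a symmetric $\vec h\in C^{K+4}$, supported in $\overline{\mathfrak A}_{\varrho+d}$, such that $D\PP(\vec u)\vec h=F$ and
\begin{equation}
|\vec h|_j\le C_Kd^{-N_K}\big(|F|_{j+m}+|\vec u|_{j+m}|F|_m\big),\qquad0\le j\le K. \label{tame}
\end{equation}
The constants $C_K,N_K$ depend only on $K$.
\end{Proposition}

Proof. Let $\mathcal Z$ be the space of symmetric $Z\in L^2(\mathfrak A_{\varrho+d})$ with $\mathcal L^*Z=0$. Such $Z$ are smooth in the interior. Put $L=K+10$. We claim that
\begin{equation}
\|Z\|_{L^2(\mathfrak A_\varrho)}\le C_Kd^{-N}\|\mathcal B^*Z\|_{H^{-L}(\mathfrak A_{\varrho+d})},\qquad N=10L+63. \label{neg2}
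\end{equation}

Write $f(t)=\|Z\|_{L^2(\mathfrak A_t)}$, and let $I$ be the norm on the right of \eqref{neg2}. For $\varrho\le t<t+\delta\le\varrho+d$ take a standard cut-off function $\varphi$ which equals $1$ on $\mathfrak A_t$ and is supported in $\mathfrak A_{t+\delta/2}$. By \eqref{obs}, interpolation and the interior elliptic estimate, we have for $0<\epsilon'<1$
\begin{align*}
f(t)&\le C\epsilon'\|\varphi\mathcal B^*Z\|_8+C(\epsilon')^{-L-7}\|\varphi\mathcal B^*Z\|_{-L}\\
&\le C\epsilon'\delta^{-9}f(t+\delta)+C_K(\epsilon')^{-L-7}\delta^{-L}I.
\end{align*}
Note that only a fixed number of derivatives of $\vec u$ enter here, however large $L$ is. Taking for $\epsilon'$ a small multiple of $\delta^9$, we get
$$f(t)\le2^{-N-1}f(t+\delta)+C_K\delta^{-N}I.$$
We iterate this with $\delta=d/2,d/4,\dots$. Since $f$ is bounded, \eqref{neg2} follows.

By \eqref{neg2}, the functional $\mathcal B^*Z\mapsto\int F\cdot Z\,dx$ is well defined and bounded on $\mathcal B^*\mathcal Z\subset H^{-L}$. The Hahn-Banach theorem gives $\vec q\in H_0^L(\mathfrak A_{\varrho+d})$ such that $F-\mathcal B\vec q$ is orthogonal to $\mathcal Z$ and
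$$\|\vec q\|_L\le C_Kd^{-N}\|F\|_0.$$
By averaging we may take $\vec q$ symmetric.

We have $\|v\|_2\le C\|\mathcal Lv\|_0$ on $H_0^2(\mathfrak A_{\varrho_*})$. For $\mathcal L_0$ this follows from ellipticity and Rellich's theorem, because a compactly supported solution of $\mathcal L_0v=0$ is analytic and hence zero. For $\mathcal L$ it follows by perturbation. So $\mathcal L$ maps the symmetric part of $H_0^2(\mathfrak A_{\varrho+d})$ onto a closed subspace of the symmetric part of $L^2$, whose orthogonal complement is $\mathcal Z$. Hence there is a symmetric $v\in H_0^2(\mathfrak A_{\varrho+d})$ with
$$\mathcal Lv=F-\mathcal B\vec q,\qquad\|v\|_2\le C_Kd^{-N}\|F\|_0.$$

Extended by zero, $v$ solves this equation in the fixed shell $\mathfrak A_{\varrho_*}$. The elliptic estimate, with the usual interpolation inequalities for products and commutators, gives for $j<L$ and a fixed $m'$
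\begin{align*}
\|v\|_{j+2}&\le C_j\big(\|F-\mathcal B\vec q\|_j+(1+|\vec u|_{j+m'})\|v\|_2\big)\\
&\le C_Kd^{-N}\big(\|F\|_j+(1+|\vec u|_{j+m'})\|F\|_0\big).
\end{align*}
We define $\vec h$ by \eqref{good}. The Sobolev embedding and the recovery of $v_3$ from $x^av_3$ cost a fixed number of derivatives. This gives \eqref{tame}. $\square$

\section{The Nash-Moser iteration}

The solution in Proposition \ref{P:solve} has a larger support than $F$. For this reason we do not quote an inverse function theorem, but carry out Moser's iteration \cite{Moser} on an increasing sequence of shells.

\begin{Proposition}\label{P:glue}
For small $\ep$ the equation \eqref{main} has a smooth symmetric solution $\vec u$ on $\mathfrak A_{\varrho_*}$ which equals $\vec u_0$ outside $\mathfrak A_{\varrho_*/2}$. Moreover $|\vec u-\vec u_*|_4\to0$ as $\ep\to0$.
\end{Proposition}

Proof. $\PP$ is a smooth nonlinear differential operator of second order in $(s_1,s_2)$. After enlarging $m\ge4$ and decreasing $\delta_0$, we therefore have, for $|\vec u-\vec u_*|_{2m},|\vec h|_{2m}\le\delta_0$,
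\begin{gather*}
|\PP(\vec u)|_j\le C_j(1+|\vec u|_{j+m}),\qquad|D\PP(\vec u)\vec h|_m\le C|\vec h|_{2m},\\
|\PP(\vec u+\vec h)-\PP(\vec u)-D\PP(\vec u)\vec h|_m\le C|\vec h|_{2m}^2.
\end{gather*}
All constants are independent of $\ep$. Put $\ell=4m+4$ and, for $i\ge0$,
$$t_{i+1}=t_i^{3/2},\qquad d_i=2^{-i-3}\varrho_*,\qquad\varrho_0=0,\qquad\varrho_{i+1}=\varrho_i+2d_i,$$
with $t_0$ large. The numbers $t_i$ grow faster than any exponential. So $d_i^{-1}\le t_i$, and we can choose integers $K_i\ge7\ell$, tending to infinity, with $C_{K_i}d_i^{-N_{K_i}}\le t_i$.

For $\vec h$ supported in $\overline{\mathfrak A}_{\varrho_i+d_i}$, put $S_i\vec h=\varphi_i\cdot(\psi_i*\vec h)$. Here $\psi_i(x)=t_i^3\psi(t_ix)$, and $\psi$ is a radial Schwartz function whose Fourier transform is $1$ near the origin. The radial cut-off function $\varphi_i$ is $1$ on $\mathfrak A_{\varrho_i+d_i}$ and is supported in $\mathfrak A_{\varrho_{i+1}}$. Outside the support of $\vec h$, the derivatives of any order $j'$ of $\psi_i*\vec h$ are $O(t_i^{j'-j}|\vec h|_j)$. Since $d_i^{-1}\le t_i$, the cut-off does not affect the usual bounds
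$$|S_i\vec h|_{j'}\le Ct_i^{j'-j}|\vec h|_j\quad(j'\ge j),\qquad|\vec h-S_i\vec h|_{j'}\le Ct_i^{j'-j}|\vec h|_j\quad(j'\le j).$$

Suppose that $\vec u_i$ is smooth and that $\PP(\vec u_i)$ is supported in $\overline{\mathfrak A}_{\varrho_i}$. Let $\vec h_i$ solve $D\PP(\vec u_i)\vec h_i=-\PP(\vec u_i)$, by Proposition \ref{P:solve} with $K=K_i$ and $d=d_i$. Put
$$\vec u_{i+1}=\vec u_i+S_i\vec h_i.$$
As $\PP$ is local, $\PP(\vec u_{i+1})$ is supported in $\overline{\mathfrak A}_{\varrho_{i+1}}$.

Write $e_i=|\PP(\vec u_i)|_m$ and $E_i(j)=1+|\vec u_i|_{j+2m}$. As long as the iterates stay within $\delta_0$ of $\vec u_*$ in $C^{2m}$, we have for $j\le K_i$
\begin{gather}
|\vec h_i|_0\le Ct_ie_i,\qquad|\vec h_i|_j\le C_jt_iE_i(j),\qquad|S_i\vec h_i|_{2m}\le Ct_i^{2m+1}e_i,\label{n1}\\
E_{i+1}(j)\le C_jt_i^{2m+1}E_i(j),\label{n2}\\
e_{i+1}\le C\big(t_i^{4m+2}e_i^2+t_i^{2m+1-7\ell}E_i(7\ell)\big).\label{n3}
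\end{gather}
We claim that
$$e_i\le t_i^{-3\ell},\qquad E_i(7\ell)\le t_i^\ell.$$
For $i=0$ this holds if we first take $t_0$ large and then $\ep$ small. If it holds for $i$, then \eqref{n3} and \eqref{n2} give
$$e_{i+1}\le Ct_i^{-5\ell}\le t_{i+1}^{-3\ell},\qquad E_{i+1}(7\ell)\le Ct_i^{3\ell/2-1}\le t_{i+1}^\ell.$$
By \eqref{n1}, $\sum_i|S_i\vec h_i|_{2m}\le Ct_0^{-1}$. So the iterates stay near $\vec u_*$, and converge in $C^{2m}$ to a solution $\vec u$. As $\ep\to0$ we can let $t_0\to\infty$, which gives the last assertion.

For any fixed $j$, \eqref{n2} holds for large $i$ and shows that $t_i^{-\ell}E_i(j)$ is bounded. Hence $|S_i\vec h_i|_j\le C_jt_i^{\ell+1}$ for every $j$, while $|S_i\vec h_i|_0\le Ct_i^{1-3\ell}$. By interpolation the series $\sum_iS_i\vec h_i$ converges in every $C^j$. $\square$

\section{Main conclusion}

We can now state the results.

\begin{Theorem}
Let $1<\gamma\le2$, $M>0$ and $a\in\mathbb R$. There is a stationary axisymmetric solution of the Einstein-Euler equations \eqref{EE} on $\mathbb R\times\mathbb R^3$, for the ideal gas (A0), with the following properties.

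(i) The gas fills a ball bounded by an analytic sphere $\mathcal S$. The vacuum region is isometric to the exterior of a timelike tube in the Kerr spacetime with parameters $(M,a)$.

(ii) An analytic sphere $\I$ divides the ball into a core and an envelope. In each of them $\mathbf g,\rho,P,U$ are $C^\infty$ up to the boundary. The metric is of class $C^{1,1}$ across $\I$ and of class $C^3$ across $\mathcal S$. The pressure is continuous, and the flow is tangent to $\I$ and $\mathcal S$. In particular there is no surface layer.

(iii) In the ball $n>0$ and $0<P<\rho/3$, and $\rho,P$ decrease strictly along each ray from the center. At $\mathcal S$ the density, the pressure and the square of the sound speed vanish exactly to the orders $2$, $3$ and $1$.

(iv) The Killing field which is the time translation at infinity is timelike everywhere, and $t$ is a global time function.
\end{Theorem}

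\begin{Theorem}
The same conclusion holds with the Kerr metric replaced by any vacuum metric which satisfies (A1).
\end{Theorem}

Proof of Theorems 1 and 2. Assume (A1), take $\ep$ small, and define $\lambda,\tau$ by \eqref{param}. We use the core of Proposition \ref{P:in} inside $\I$, and the vacuum metric $(\nu^\lambda,\omega^\lambda)$ outside $\mathcal S$. Between them we use the solution of Proposition \ref{P:glue}, continued by $\vec u_-$ and $\vec u_+$. The values of $(\sigma,V)$ agree on the overlaps, by the uniqueness in the implicit function theorem. So we have a smooth solution of \eqref{E} in the whole envelope, and by Proposition \ref{P:rot} a solution of \eqref{EE}. Propositions \ref{P:junc} and \ref{P:out} give (ii).

In each layer $\rho/\ep$ and $P/\ep^2$ converge to $\br$ and $\bar P$, in $C^2$ in the core and in $C^1$ in the envelope. Near $\mathcal S$ they are the square and the cube of $R^\ep-|\mathcal T(x)|$, times positive factors which converge with all derivatives. Together with the downward jump of $\br$ at $r_c$, this gives the positivity and the monotonicity. Also $P/\rho=O(\ep)$ uniformly. So $(\rho,P)$ is a state of the gas (A0), and the square $\gamma P/(\rho+P)$ of the sound speed has a simple zero on $\mathcal S$. This proves (iii).

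The metric is uniformly close to the Minkowski metric in the star, and the coordinates used there rotate with angular velocity $O(\ep^2)$ relative to infinity. This proves (iv).

Finally we multiply the metric by $\lambda^{-2}$, and $n,\rho,P$ by $\lambda^2$. This preserves \eqref{EE} and (A0), the entropy being shifted by a constant. The exterior becomes the given vacuum metric, and Theorem 2 is proved.

Theorem 1 for $a>0$ is a special case. The case $a<0$ follows by the reflection $\phi\mapsto-\phi$. For $a=0$ we rescale the equilibrium of Section 3. $\square$

\medskip
{\bf Remark.} The stars obtained are much larger than their gravitational radius. In this regime the flow in the core cannot be omitted from the construction. Without it, the right-hand side of \eqref{balance} is negative for every rotation law $\Omega_*(r)\not\equiv0$, and the star is too oblate. The theorems leave open whether the Kerr metric has a source which is barotropic, or smooth throughout its interior, or in purely circular motion.

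\end{document}
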